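\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\rb}{{\overline{\rho}}}
\newcommand{\phz}{\varphi}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\nr}{nr}

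\begin{document}

\title{The components of a generic crystalline deformation ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the irreducible components of potentially crystalline deformation rings at a general residual representation, for every $p$-adic field, dimension, Hodge type and inertial type. The generic fiber of each component is an open polydisc, and the multiplicity of its special fiber is a power of $p$. Hence the number of components is congruent to the Breuil--M\'ezard multiplicity modulo $p-1$, and equals it when that multiplicity is less than $p$. We then show that, over every $p$-adic field and in every dimension at least two, the number of formally smooth components is unbounded as the weights vary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Components of deformation rings}
Let $p$ be a prime, let $K/\Qp$ be a finite extension, and let $\rb$ be an $n$-dimensional mod $p$ representation of $G_K$. Kisin \cite{Ki08} constructed a ring $R^{\lambda,\tau}_\rb$ parametrizing the potentially crystalline lifts of $\rb$ of Hodge type $\lambda$ and inertial type $\tau$. The patching method proves automorphy one irreducible component at a time, so one wants to know what the components of this ring are.

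In the Barsotti--Tate case they are the connected components of a projective variety of lattices, the Kisin variety of $\rb$ \cite{Ki09}. Kisin conjectured that, under a hypothesis on $\rb$, these are distinguished by their \'etale and multiplicative ranks. Levin and Wang-Erickson \cite{LWE} explained these invariants as contact between the Harder--Narasimhan (HN) polygon of a Kisin module and its Hodge polygon. They extended them to all weights and to reductive groups, with the components of crystalline deformation rings as a motivation \cite[\S5.1]{LWE}. In higher weight, however, little is known about those components outside the case of $\GL_2(\Qp)$.

We study the question for all $K$, $n$, $\lambda$ and $\tau$, when $\rb$ is a general point of the moduli stack of Emerton and Gee \cite{EG}. The answer is governed by multiplicities and cannot be read off from the Kisin variety.

\subsection{The structure theorem}
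Let $\cZ$ be an irreducible component of the special fiber of the potentially crystalline stack $\cX^{\lambda,\tau}$, and let $m$ be its multiplicity. For regular $\lambda$, the component $\cZ$ is labeled by a Serre weight, and $m$ is the integer that the Breuil--M\'ezard conjecture expresses through the representation theory of $\GL_n(\cO_K)$. Components of deformation rings are always taken after a large enough finite extension of the coefficients.

\begin{thm}[Theorem \ref{thm:structure}]\label{thm:A}
There are a dense open substack $\cU\subset\cZ$ and a decomposition
\[
m=p^{a_1}+\dots+p^{a_c}
\]
with the following properties for every $\rb\in\cU(\overline{\F}_p)$.
\begin{enumerate}
\item The ring $R^{\lambda,\tau}_\rb$ has exactly $c$ irreducible components. The generic fiber of each is an open polydisc.
\item The special fiber of the $i$th component has multiplicity $p^{a_i}$. The component is formally smooth if and only if $a_i=0$.
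\item If $\tau$ is trivial, then the Newton polygon and the mod $p$ Kisin module, hence also its HN-polygon, are constant on each component.
\end{enumerate}
\end{thm}

\begin{cor}[Corollary \ref{cor:count}]
We have $c\equiv m \pmod{p-1}$, and $c$ is at least the sum of the base $p$ digits of $m$. If $m<p$, there are exactly $m$ components and all are formally smooth.
\end{cor}

The proof normalizes the whole stack instead of a single local ring. By the reduced fiber theorem the normalization is generically smooth. Its special fiber is a finite cover of $\cZ$ of degree $m$. The separable part of this cover counts components, and the inseparable part gives their multiplicities.

\subsection{Growth with the weight}
Theorem \ref{thm:A} alone would allow a few components of very large multiplicity. Our second result shows that the number of components is in fact unbounded. The mild condition that a Serre weight $\sigma$ be \emph{non-Steinberg} is recalled in \S\ref{subsec:stacks}; the trivial weight satisfies it.

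\begin{thm}[Theorem \ref{thm:growth}]\label{thm:B}
Let $p$ and $K$ be arbitrary, let $n\geq2$, and let $\sigma$ be a non-Steinberg Serre weight. For every $N$ there is a regular Hodge type $\lambda$ with the following property. For all $\rb$ in a dense open substack of the component $\cX_\sigma$, the crystalline deformation ring $R^\lambda_\rb$ has at least $N$ formally smooth irreducible components, with pairwise distinct Newton polygons.
\end{thm}

So over no fixed field can the components be classified by a bounded amount of data, such as the set of contact points of two polygons.

The proof is local and does not use the Breuil--M\'ezard conjecture. It adapts the infinite fern. A crystalline representation with distinct Frobenius eigenvalues has $n!$ refinements, and each non-critical one can be deformed to nearby weights. Usually this is done for a fixed $\rb$, where it produces new points with no control of their components. We do it for an entire family whose reduction dominates $\cX_\sigma$. Theorem \ref{thm:A} then forces the $n!$ new families onto different components, and the process can be repeated.

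Two limitations should be stated. The open substack $\cU$ depends on $(\lambda,\tau)$ and is not explicit. We also do not decide whether some $a_i$ can be positive, so the equality $c=m$ remains open when $m\geq p$.

\subsection{Applications in dimension two}
Where $m$ is known, the results become numerical. In \S\ref{sec:examples} we find Kisin varieties consisting of one point for which the number of components of the deformation ring is a Catalan number. We also show, for odd $p$ and every $K$, that two-dimensional potentially Barsotti--Tate deformation rings have arbitrarily many components.

\subsection{Related results}
For $\GL_2(\Qp)$, finer results are available for explicit classes of $\rb$. An \cite{An} determines the number and multiplicities of the components for wild principal series types. Bergdall and Pollack \cite{BP} study how slopes vary over the moduli stack. The paper \cite{Dist} proves that the number of formally smooth crystalline components grows linearly with the weight for a wide class of $\rb$. Theorem \ref{thm:B} gives no rate, but applies to all $p$, $K$ and $n\geq 2$.

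In higher dimension, Chen and Nie \cite{CN} found counterexamples to Kisin's conjecture. Le, Le Hung, Levin and Morra \cite{LLHLM} observed that local models need not be unibranch. Bartlett, Le Hung and Levin \cite{BLL} extended Kisin's method to dimension three in minimal regular weight. General points of the moduli stack were used in \cite{BCGNT} to prove generic reducedness in minimal regular weight.

The infinite fern is due to Gouv\^ea and Mazur \cite{GM}; for local versions in all dimensions see \cite{Ch,Na}. The use of trianguline families to change the weight without changing the reduction comes from Berger \cite{Be12} and Chenevier \cite{Ch}. The approximation argument in \S\ref{sec:perturb} is adapted from Kedlaya and Liu \cite[\S7]{KL}; see also \cite{He}.

\subsection{Notation}
Let $\pi$ be a uniformizer of $K$, let $e$ and $f$ be the ramification and residue degrees, and put $g=ef$ and $q=p^f$. The coefficient field is a finite extension $E/\Qp$, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge $E$ freely, and $\kappa$ runs over the $g$ embeddings $K\to E$. The valuation $v$ satisfies $v(p)=1$. A \emph{point} of a $p$-adic $\cO$-algebra is a continuous homomorphism to the integers of a finite extension of $E$.

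The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. A Hodge type $\lambda$ is a list of Hodge--Tate weights $\lambda_{\kappa,1}\leq\dots\leq\lambda_{\kappa,n}$, which we take to be non-negative after a twist. It is \emph{regular} if all these inequalities are strict. We omit $\tau$ when it is trivial. If $\phz^f$ has eigenvalues $\alpha_i$ on $D_{\mathrm{cris}}(\rho)$, the \emph{slopes} of $\rho$ are the numbers $v(\alpha_i)/f$, listed in increasing order. Deformation rings are framed.

\section{Generic deformation rings}

In this section we prove Theorem \ref{thm:A}. After recalling the moduli stacks, we construct a convenient chart (Proposition \ref{prop:chart}) and a family of Kisin modules on it.

\subsection{The moduli stacks}\label{subsec:stacks}
Let $\cX$ be the stack of rank $n$ \'etale $(\phz,\Gamma)$-modules for $K$. We use the following results.

\begin{enumerate}
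\item[(a)] There is a closed substack $\cX^{\lambda,\tau}\subset\cX$ whose points over integer rings are the lattices in potentially crystalline representations of type $(\lambda,\tau)$. It is a $p$-adic formal algebraic stack, flat and of finite type over $\cO$, and $R^{\lambda,\tau}_\rb$ is a versal ring for it at $\rb$ \cite[\S4.8]{EG}.

\item[(b)] The stack $\cX_{\mathrm{red}}$ is equidimensional of dimension $gn(n-1)/2$. So is the special fiber of $\cX^{\lambda,\tau}$ when $\lambda$ is regular. The irreducible components $\cX_\sigma$ of $\cX_{\mathrm{red}}$ are labeled by Serre weights \cite[Thms.\ 4.8.14, 6.5.1]{EG}.

\item[(c)] A general point of $\cX_\sigma$ is a successive extension of characters $\overline\chi_1,\dots,\overline\chi_n$ whose restrictions to inertia are determined by $\sigma$. Call $\sigma$ \emph{non-Steinberg} if there is no $i$ such that the $i$th gap of its highest weight is $p-1$ at every embedding. In that case the unramified parts of the $\overline\chi_i$ range over a dense subset of $\mathbb{G}_m^n$ \cite[\S5.5]{EG}.

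\item[(d)] The ring $R^{\lambda,\tau}_\rb[1/p]$ is regular, of dimension $n^2+gn(n-1)/2$ when $\lambda$ is regular. For trivial $\tau$ it carries a family of filtered $\phz$-modules, and the resulting map to the moduli of filtered $\phz$-modules is formally smooth at closed points \cite[\S\S2.5--2.7, Prop.\ 3.3.1, Thm.\ 3.3.8]{Ki08}.
\end{enumerate}

Let $\Spf A\to\cX^{\lambda,\tau}$ be smooth, and let $y$ be an $\F$-point of $A$ mapping to $\rb$. Complete the fiber product of $\Spf A$ and $\Spf R^{\lambda,\tau}_\rb$ at a point above $y$. By (a), this gives an isomorphism
\begin{equation}\label{eq:versal}
R^{\lambda,\tau}_\rb[\![X_1,\dots,X_r]\!]\cong\widehat{A}_y[\![X'_1,\dots,X'_{r'}]\!]
\end{equation}
compatible with the Galois representations on both sides. Adding power series variables does not affect the set of components, their multiplicities, or the formal smoothness of a component or of its normalization. We may therefore study these on $\widehat A_y$.

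\subsection{Normalized charts}

\begin{defn}
A \emph{smooth base} is a flat, $p$-adically complete $\cO$-algebra $B$ such that $B/\varpi$ is smooth and geometrically integral over $\F$. To \emph{shrink} $B$ is to replace it by $B\langle 1/b\rangle$ for some $b\in B\setminus\varpi B$.
\end{defn}

Every non-zero element of $B[1/p]$ becomes a power of $\varpi$ times a unit of $B$ after shrinking. In particular, shrinking moves $\Sp B[1/p]$ inside any given dense Zariski open subset.

Fix a component $\cZ$ of the special fiber of $\cX^{\lambda,\tau}$, with its reduced structure, and let $m$ be its multiplicity.

\begin{prop}\label{prop:chart}
After enlarging $E$, there is a smooth morphism $\Spf A\to\cX^{\lambda,\tau}$ with these properties.
\begin{enumerate}
\item The scheme $U=(\Spec A/\varpi)_{\mathrm{red}}$ is smooth and irreducible, and maps smoothly onto a dense open substack of $\cZ$.
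\item The normalization of $A$ is a finite product $B=\prod_jB_j$ of smooth bases. It is finite over $A$, and $B[1/p]=A[1/p]$.
\item Each $V_j=\Spec B_j/\varpi$ maps to $U$ by a finite flat universal homeomorphism of degree $p^{b_j}$ followed by a finite \'etale cover of degree $s_j$.
\item We have $m=\sum_js_jp^{b_j}$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with an affine smooth chart that meets $\cZ$ and no other component, and restrict it so that (1) holds. By \eqref{eq:versal} and (d), the ring $A[1/p]$ is regular. We apply the reduced fiber theorem of Grauert and Remmert \cite[Thm.\ 1.3]{BLR}. It says that, after a finite extension of $E$, the integral closure $B$ of $A$ in $A[1/p]$ is finite over $A$ and $B/\varpi$ is geometrically reduced. Such an extension changes $A/\varpi$ only by extending $\F$, so $m$ is unchanged.

Enlarge $\F$ so that the components of $\Spec B/\varpi$ are geometrically irreducible. Then replace $U$ by a small principal open subset, and $A$ and $B$ by the corresponding completed localizations. Since $B$ is finite over $A$, we can arrange that these components are smooth, disjoint, and finite flat over $U$. Lifting idempotents gives (2). The function field of $V_j$ is purely inseparable over a separable extension of that of $U$. This factorization spreads out over a smaller $U$, giving (3).

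Let $\eta$ be the generic point of $U$. The local ring $A_\eta$ has dimension one, and $B_\eta/A_\eta$ has finite length. Multiplication by $\varpi$ is injective on $A_\eta$ and $B_\eta$, so its two cokernels have the same length. These lengths are $m$ and $\sum_j\deg(V_j/U)$.
\end{proof}

The proposition remains true when $U$ is replaced by a smaller principal open subset. By finiteness, this lets us move each $V_j$ inside any given non-empty open subset of itself.

Say that a crystalline representation is \emph{in general position} if its Frobenius eigenvalues are distinct and every $\phz$-stable flag is in general position with respect to the Hodge filtration at every $\kappa$.

\begin{lem}\label{lem:general}
Suppose that $\tau$ is trivial. Then the points in general position are Zariski dense in $\Spec B_j[1/p]$.
\end{lem}

\begin{proof}
The moduli stack of filtered $\phz$-modules of type $\lambda$ is smooth and irreducible, and general position is a non-empty open condition on it. By (d), the condition holds on a dense open subset of $\Spec R^\lambda_\rb[1/p]$. By \eqref{eq:versal}, it holds at a dense set of points of $\widehat A_y[1/p]$ for any closed point $y\in U$. The domain $B_j$ embeds in its completion at a point above $y$, which is a factor of $B\otimes_A\widehat A_y$. The claim follows.
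\end{proof}

\subsection{Kisin modules in families}

\begin{lem}\label{lem:free}
Let $B$ be a smooth base. A finite projective $(B/\varpi)(\!(T)\!)$-module becomes free after shrinking $B$.
\end{lem}

\begin{proof}
Choose a finitely generated $(B/\varpi)[\![T]\!]$-submodule $L$ that spans it, and shrink so that $L/TL$ is free. This base change is flat, so $L$ remains $T$-torsion free. A lift of a basis of $L/TL$ is then a basis of $L$.
\end{proof}

\begin{prop}\label{prop:kisin}
Let $B$ be a smooth base with a morphism $\Spf B\to\cX^\lambda$, and write $\rho_x$ for the lattice at a point $x$. After shrinking, there is a projective Kisin module $\fM$ over $B$ whose specialization at every $x$ is the Kisin module of $\rho_x$.
\end{prop}

\begin{proof}
Restriction to the Kummer extension $K_\infty$ gives an \'etale $\phz$-module over $B$ \cite[\S3.7]{EG}. By Lemma \ref{lem:free}, applied for each embedding of the residue field of $K$, we may assume it is free. Let $h=\max\lambda_{\kappa,i}$. Modulo each power of $\varpi$, its lattices of height at most $h$ are parametrized by a projective scheme \cite[Thm.\ 2.5]{PR}. These form a proper formal scheme $\cY\to\Spf B$. Let $Y\to S=\Sp B[1/p]$ be its generic fiber.

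Each $\rho_x$ has exactly one such lattice; see \cite[Prop.\ 2.1.12, Lem.\ 2.1.15]{Ki06} and \cite[\S1.6]{Ki08}. Thus $Y_{\mathrm{red}}\to S$ is proper and bijective on $\overline{\mathbb{Q}}_p$-points. It is therefore finite and birational. As $S$ is normal, it is an isomorphism.

By Raynaud's theory, the resulting section $S\to Y$ extends to an admissible blow-up of $\Spf B$. An open ideal of $B$ has the form $\varpi^aJ$ with $J\not\subset\varpi B$. So the blow-up becomes an isomorphism after shrinking.
\end{proof}

\subsection{The components}

\begin{thm}\label{thm:structure}
There are a dense open substack $\cU\subset\cZ$ and integers $a_1,\dots,a_c\geq0$ with $\sum p^{a_i}=m$, such that for every $\rb\in\cU(\overline\F_p)$ the ring $R^{\lambda,\tau}_\rb$ has exactly $c$ irreducible components. These can be ordered as $\Spec R_1,\dots,\Spec R_c$ so that the following hold.
\begin{enumerate}
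\item The normalization of $R_i$ is a power series ring over $\cO$, and the generic fiber of $\Spf R_i$ is an open polydisc.
\item The Hilbert--Samuel multiplicity of $R_i/\varpi$ is $p^{a_i}$. The ring $R_i$ is formally smooth if and only if $a_i=0$.
\item Suppose that $\tau$ is trivial. Then all points of $R_i$ have the same slopes, which do not depend on $\rb$. They have distinct Frobenius eigenvalues, and their Kisin modules have isomorphic reductions.
\end{enumerate}
\end{thm}

\begin{proof}
Take the chart of Proposition \ref{prop:chart}, and let $\cU$ be the image of $U$. Let the list $(a_i)$ contain $s_j$ copies of $b_j$ for each $j$. Given $\rb$, choose $y\in U$ above it. Enlarge $\F$ so that $y$ and all points $z\in\coprod V_j$ above $y$ are rational. There are $c=\sum s_j$ such points $z$, and
\[
B\otimes_A\widehat A_y=\prod_z\widehat B_z .
\]
Each factor is a power series ring over $\cO$. The product is finite over $\widehat A_y$ and agrees with it after inverting $p$. It is therefore the normalization of $\widehat A_y$, and the components of $\widehat A_y$ are its images $A_z\subset\widehat B_z$. Together with \eqref{eq:versal}, this gives the count and (1).

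Suppose that $z\in V_j$. The reduced quotient of $A_z/\varpi$ is the regular ring $\widehat\cO_{U,y}$. So the multiplicity of $A_z/\varpi$ is its length at the generic point. As in the proof of Proposition \ref{prop:chart}(4), this is the rank of $\widehat B_z/\varpi$ over $\widehat\cO_{U,y}$, namely $p^{b_j}$. If $b_j=0$, then $A_z\to\widehat B_z$ is surjective modulo $\varpi$, so $A_z=\widehat B_z$. If $b_j>0$, the multiplicity rules out formal smoothness. This proves (2).

For (3), make $U$ smaller so that each $B_j$ carries a Kisin module $\fM$ as in Proposition \ref{prop:kisin}. At every point of $\widehat B_z$, its reduction is the fiber $\fM_z$. The characteristic polynomial of $\phz^f$ on $(\fM/u\fM)[1/p]$ has coefficients in $B_j[1/p]$, and specializes to that of $\phz^f$ on $D_{\mathrm{cris}}(\rho_x)$. Its discriminant is non-zero by Lemma \ref{lem:general}. Make $U$ smaller again, so that the discriminant and all non-zero coefficients are powers of $\varpi$ times units. Then the roots are distinct at every point of $B_j$, and their valuations are constant.
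\end{proof}

\begin{cor}\label{cor:count}
The number $c$ satisfies $c\equiv m\pmod{p-1}$, and lies between the sum of the base $p$ digits of $m$ and $m$ itself. The number of formally smooth components is congruent to $m$ modulo $p$. If $m<p$, then $c=m$ and every component is formally smooth.
\end{cor}

\begin{proof}
All claims follow from $m=\sum p^{a_i}$. For the lower bound, replacing $p$ equal terms by their sum shortens the expression, and repeating this leads to the base $p$ expansion.
\end{proof}

\section{Perturbing \'etale families}\label{sec:perturb}

In this section we show that a small deformation of a family of \'etale $(\phz,\Gamma)$-modules is \'etale and has the same reduction (Proposition \ref{prop:perturb}). The reduction is allowed to vary over the base.

\subsection{Rings}
Let $B$ be a smooth base and $S=\Sp B[1/p]$. Let $k'$ be the residue field of $K(\mu_{p^\infty})$. Extend $v$ to $W(k')\otimes B[1/p]$ so that the unit ball is $W(k')\otimes B$. For a Laurent series with coefficients in this ring, set
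\[
w_s\Big(\sum a_iT^i\Big)=\inf_i\,\big(v(a_i)+is\big).
\]
This is a concave function of $s$. For an interval $I\subset(0,\infty)$, let $\cR^I$ be the ring of series with $v(a_i)+is\to\infty$ as $|i|\to\infty$, for all $s\in I$. The Robba ring is $\cR=\bigcup_r\cR^{(0,r]}$. Let $\bA^\dagger\subset\cR$ be the subring of series with integral coefficients. We take the usual overconvergent coordinate $T$ \cite[\S2.2]{KPX}, so that for small $s$
\[
w_{s/p}(\phz x)=w_s(x),\qquad w_s(\gamma x)=w_s(x)\quad(\gamma\in\Gamma).
\]

Porat \cite{Po} proved that $p$-adic completion identifies projective \'etale $(\phz,\Gamma)$-modules of rank $n$ over $\bA^\dagger$ with morphisms $\Spf B\to\cX$. The element $\varpi$ lies in the Jacobson radical of $\bA^\dagger$. So by Lemma \ref{lem:free} such a module is free after shrinking $B$.

\subsection{Stability of the reduction}

\begin{prop}\label{prop:perturb}
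Let $D$ be a free \'etale $(\phz,\Gamma)$-module over $\bA^\dagger$. Let $\bD$ be a closed polydisc, and let $\cD$ be a $(\phz,\Gamma)$-module over the Robba ring of $S\times\bD$ with $\cD_0=D\otimes\cR$. For all $t\in\bD(E)$ close enough to $0$, there is an \'etale $(\phz,\Gamma)$-module $D_t$ over $\bA^\dagger$ such that
\[
D_t\otimes\cR=\cD_t\qquad\text{and}\qquad D_t/p\cong D/p.
\]
\end{prop}

\begin{proof}
Fix a basis of $D$. Let $P$ be the matrix of $\phz$, and let $G_\gamma$ be the matrices of finitely many topological generators $\gamma$ of $\Gamma$. Choose $r$ so small that all the data are defined on $(0,r]$, and put $s_0=r/p$. By integrality and concavity, there is $h\geq0$ with
\[
w_s(P^{\pm1})\geq-hs,\qquad w_s(G_\gamma)\geq-hs\qquad(0<s\leq r).
\]
Put $b=2+3hr$.

Lift the basis to sections of $\cD$ over the annulus $[s_0,r]$. On a smaller polydisc these form a basis. In this basis, the Frobenius of $\cD_t$ has a matrix over $\cR^{[s_0,s_0]}$ and each $\gamma$ has a matrix over $\cR^{[s_0,r]}$. These tend to $P$ and $G_\gamma$ as $t\to0$. Take $t$ so small that the first is $(1+Y)P$ with $w_{s_0}(Y)\geq b$, and the others differ from $G_\gamma$ by matrices with $w_s\geq b$ on $[s_0,r]$.

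\textbf{Step 1: Frobenius.} Suppose that the Frobenius matrix is $(1+Z+Y)P$, where the coefficients of $Z$ have valuation at least $1$, and
\[
w_{s_0}(Z)\geq b,\qquad w_{s_0}(Y)\geq b'\geq b.
\]
Initially this holds with $Z=0$ and $b'=b$. Write $Y=Y'+Y''$, where $Y'$ collects the monomials $aT^i$ with $v(a)\geq1$. A monomial of $Y''$ has $is_0>b'-1>0$. Hence $Y''$ converges on $[s_0,r]$, and
\[
w_r(Y'')\geq b'+(p-1)(b'-1).
\]
Change the basis by $1+Y''$, and put $Z_1=Z+Y'$. The new Frobenius matrix is
\[
\big(1+(1+Y'')^{-1}Z_1\big)\big(1+P\phz(Y'')P^{-1}\big)P .
\]
Since $(p-1)(b'-1)-2hs_0\geq1$, this has the form $(1+Z_1+Y_1)P$ with $w_{s_0}(Y_1)\geq b'+1$.

Iterating, we obtain a change of basis that differs from $1$ by a matrix with $w_s\geq b$ on $[s_0,r]$. In the new basis Frobenius has matrix $P'=(1+Z)P$, where the coefficients of $Z$ have valuation at least $1$ and $w_{s_0}(Z)\geq b$. Then $Z$ converges on $(0,s_0]$, and by concavity
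\[
w_s(Z)\geq1+(b-1)s/s_0\geq1+3hs\qquad(0<s\leq s_0).
\]
So $P'\in\GL_n(\bA^\dagger)$, $P'\equiv P\pmod p$, and $w_s(P'^{\pm1})\geq-hs$ for $s\leq s_0$. The relation $\mathbf e=\phz(\mathbf e)P'^{-1}$ extends the new basis $\mathbf e$ from $[s_0,r]$ to $(0,r]$. Let $D_t$ be its $\bA^\dagger$-span.

\textbf{Step 2: the action of $\Gamma$.} Fix a generator $\gamma$, put $G=G_\gamma$, and let $G+H$ be the matrix of $\gamma$ in the basis $\mathbf e$. We claim that
\begin{equation}\label{eq:H}
w_s(H)\geq1+2hs\qquad(0<s\leq r).
\end{equation}
On $[s_0,r]$ we have $w_s(H)\geq b-hr$, which suffices. Since $\phz$ and $\gamma$ commute on both $D$ and $\cD_t$,
\[
H=P'\phz(H)\gamma(P')^{-1}+Q,\qquad Q=(1+Z)G(1+\gamma Z)^{-1}-G .
\]
For $s\leq s_0$ we have $w_s(Q)\geq1+2hs$. If \eqref{eq:H} holds at $ps$, the first term has valuation at least $1+2hps-2hs\geq1+2hs$ at $s$. So \eqref{eq:H} follows by induction on the intervals $[r/p^{k+1},r/p^k]$.

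Letting $s\to0$ shows that the coefficients of $H$ have valuation at least $1$. Thus $G+H\in\GL_n(\bA^\dagger)$ and $G+H\equiv G\pmod p$. By continuity, the same holds for every element of $\Gamma$. The action is continuous for the $(p,T)$-adic weak topology, because on integral series convergence for $w_r$ implies weak convergence.
\end{proof}

\section{Multiplying components}

\subsection{The growth theorem}
Call a sequence $\nu=(\nu_1,\dots,\nu_n)$ \emph{separated} if $\nu_{i+1}-\nu_i>1$ for all $i$. Let $\lambda$ be regular, and let $\cZ$ be a component of the special fiber of $\cX^\lambda$. Write $\cN(\lambda,\cZ)$ for the set of separated sequences that occur as the slopes of a formally smooth component of $R^\lambda_\rb$, for general $\rb\in\cZ$. This is well defined by Theorem \ref{thm:structure}.

\begin{thm}\label{thm:growth}\leavevmode
\begin{enumerate}
\item Given $(\lambda,\cZ)$, there are positive integers $M$ and $C$ with the following property. Let $t=(t_{\kappa,i})$ consist of non-negative multiples of $M$ with $t_{\kappa,i+1}-t_{\kappa,i}\geq C$. If $\cN(\lambda,\cZ)$ is non-empty, then $\cZ$ is a component of the special fiber of $\cX^{\lambda+t}$, and
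\[
\#\cN(\lambda+t,\cZ)\geq n!\cdot\#\cN(\lambda,\cZ).
\]
\item If $\sigma$ is non-Steinberg, then $\cN(\lambda,\cX_\sigma)$ is non-empty for some regular $\lambda$.
\end{enumerate}
In particular, for $n\geq2$ and $\sigma$ non-Steinberg, $\#\cN(\lambda,\cX_\sigma)$ is unbounded.
\end{thm}

To prove (1), we triangulate the family on a factor $B_j$ of the normalized chart, using any ordering of the Frobenius eigenvalues. We then deform the weights of the triangulation. Proposition \ref{prop:perturb} shows that the reduction of the family does not change, so the new family still dominates $\cZ$. The ordinary component gives (2).

\subsection{Triangulations}
Write $\cR(\delta)$ for the rank one $(\phz,\Gamma)$-module attached to a character $\delta$ of $K^\times$, and $\nr(\alpha)$ for the unramified character with $\pi\mapsto\alpha$. For a regular $\lambda$ and an ordered tuple $\alpha$, put
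\[
\delta_i(\alpha,\lambda)=\nr(\alpha_i)\prod_\kappa\kappa^{-\lambda_{\kappa,i}} .
\]
A crystalline representation of type $\lambda$ in general position has a triangulation with these parameters, for each ordering $\alpha$ of its Frobenius eigenvalues. Here $\delta_1$ is the parameter of the subobject. This follows from the equivalence between filtered $\phz$-modules and crystalline $(\phz,\Gamma)$-modules \cite{Be08}; see \cite{Na}. We recall the proof of the standard converse.

\begin{lem}\label{lem:cris}
Let $\Delta$ be a $(\phz,\Gamma)$-module with coefficients in a finite extension of $E$, triangulated with parameters $\delta_i(\alpha,\lambda)$. Suppose that $\alpha_i/\alpha_j\neq q$ for all $i,j$. Then $\Delta$ is crystalline of type $\lambda$, with Frobenius eigenvalues $\alpha_i$.
\end{lem}

\begin{proof}
Suppose inductively that the $i$th step $\Delta_i$ is de Rham. All weights of $\Delta_i(\delta_{i+1}^{-1})$ are negative. So its $B_{\mathrm{dR}}^+$-representation is a sum of twists $B_{\mathrm{dR}}^+(a)$ with $a>0$, and has vanishing $H^1$. Hence $\Delta_{i+1}$ is de Rham.

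By the monodromy theorem \cite{Be08}, $\Delta$ is potentially semistable. On its Weil--Deligne representation, inertia acts unipotently with finite image, hence trivially. The monodromy operator vanishes by the hypothesis on $\alpha$.
\end{proof}

We use three results of Kedlaya, Pottharst and Xiao \cite{KPX}.
\begin{enumerate}
\item[(e)] Over an affinoid, the cohomology of a $(\phz,\Gamma)$-module is a perfect complex in degrees $[0,2]$, compatible with base change (Thms.\ 4.4.3, 4.4.5).
\item[(f)] If $\delta$ is $\nr(\beta)$ times an algebraic character and $\beta\notin\{1,q^{-1}\}$, then $H^0(\cR(\delta))=H^2(\cR(\delta))=0$ (Prop.\ 6.2.8).
\item[(g)] Suppose that a $(\phz,\Gamma)$-module over a reduced rigid space is strictly trianguline at a Zariski dense set of points, with parameters given by analytic characters $\delta_i$. Then over a dense Zariski open subset it has a triangulation whose graded pieces are the $\cR(\delta_i)$, up to twists by line bundles (Cor.\ 6.3.10). A triangulation is strict whenever $H^0(\cR(\delta_j\delta_i^{-1}))=0$ for $j>i$.
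\end{enumerate}

\subsection{Change of weight}
For an integer tuple $t=(t_{\kappa,i})$, put $\overline t_i=\frac1g\sum_\kappa t_{\kappa,i}$.

\begin{prop}\label{prop:fern}
Let $\nu\in\cN(\lambda,\cZ)$ and $w\in S_n$. There is an integer $M\geq1$ with the following property. Suppose that $M$ divides every $t_{\kappa,i}$, that $\lambda'=\lambda+t$ is a regular Hodge type, and that
\[
\nu'=(\nu_{w(i)}+\overline t_i)_i
\]
is separated. Then $\cZ$ is a component of the special fiber of $\cX^{\lambda'}$, and $\nu'\in\cN(\lambda',\cZ)$.
\end{prop}

\begin{proof}
\textbf{Step 1: triangulating the family.} By the proof of Theorem \ref{thm:structure}, some factor $B_j$ of a normalized chart has slopes $\nu$ and $b_j=0$. Call it $B$, and put $V=\Spec B/\varpi$ and $S=\Sp B[1/p]$. Then $V\to U$ is \'etale, so $V\to\cZ$ is smooth. This remains true when we shrink $B$. Let $D$ be the corresponding module over $\bA^\dagger$, which we may assume is free.

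The slopes are distinct, and the coefficients of the characteristic polynomial of Frobenius are powers of $\varpi$ times units. By Hensel's lemma its roots lie in $B[1/p]^\times$. Order them as $\alpha_1,\dots,\alpha_n$ with $v(\alpha_i)/f=\nu_{w(i)}$, and put $\delta_i=\delta_i(\alpha,\lambda)$.

As $\nu$ is separated, (f) applies to $\delta_i\delta_j^{-1}$ at every point of $S$, for all $i\neq j$. By Lemma \ref{lem:general} and (g), after shrinking $B$ the module $D\otimes\cR$ has a triangulation with graded pieces $\cR(\delta_i)$.

\textbf{Step 2: moving the weights.} For $z\in K^\times$, put $\ell_\kappa(z)=\log\kappa(z\pi^{-\mathrm{ord}_K(z)})$. On a small polydisc $\bD$ with coordinates $t_{\kappa,i}$, define
\[
\delta_{i,t}=\delta_i\cdot\exp\Big(-\sum_\kappa t_{\kappa,i}\ell_\kappa\Big).
\]
For $i<j$, the coherent sheaf $H^2(\cR(\delta_{i,t}\delta_{j,t}^{-1}))$ on $S\times\bD$ vanishes along $S\times\{0\}$, by (e) and (f). Its annihilator therefore contains a function equal to $1$ at $t=0$. So the sheaf vanishes after we make $\bD$ smaller.

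We extend the triangulation over $S\times\bD$ one step at a time. Suppose that its $i$th step has been extended to $\cD_i$, with parameters $\delta_{1,t},\dots,\delta_{i,t}$. Then $H^2(\cD_i(\delta_{i+1,t}^{-1}))=0$. By (e), the formation of $H^1$ commutes with restriction to $t=0$, so the next extension class lifts. We obtain a module $\cD$ over $S\times\bD$ with parameters $\delta_{i,t}$ and $\cD_0=D\otimes\cR$.

\textbf{Step 3: the new crystalline family.} Choose $M$ so divisible that Proposition \ref{prop:perturb} applies to every integer tuple $t$ divisible by $M$, and so that $\exp(M\ell_\kappa(z))=\kappa(z)^M$ for $z\in\cO_K^\times$. For such a tuple,
\[
\delta_{i,t}=\delta_i(\alpha',\lambda'),\qquad\alpha'_i=\alpha_i\prod_\kappa\kappa(\pi)^{t_{\kappa,i}},\qquad v(\alpha_i')/f=\nu_i' .
\]
The module $D_t$ gives a morphism $\Spf B\to\cX$. By Lemma \ref{lem:cris}, every point of $B$ gives a crystalline representation of type $\lambda'$ with slopes $\nu'$. An ideal of $B$ vanishing at all points is zero, so the morphism factors through the closed substack $\cX^{\lambda'}$.

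Its reduction is the original smooth morphism $V\to\cZ$. Hence $\cZ$ lies in the special fiber of $\cX^{\lambda'}$. By (b), it is an irreducible component of that fiber.

\textbf{Step 4: identifying the component.} Apply Proposition \ref{prop:chart} to $(\lambda',\cZ)$, and mark the resulting objects with primes. Take $U'$ small enough that the slopes are constant on each $B'_j$. The images of $V$ and $U'$ in $\cZ$ are dense and open, so they meet. Thus
\[
\Spf B\times_{\cX^{\lambda'}}\Spf A'
\]
is a non-empty formal algebraic space, smooth over $\Spf B$. After enlarging $E$, choose a smooth base $\widetilde B$ with $\Spf\widetilde B$ \'etale over it, and put $\widetilde V=\Spec\widetilde B/\varpi$. The map $\widetilde V\to U'$ is smooth, because $\widetilde V$ is \'etale over $V\times_\cZ U'$.

The ring $\widetilde B$ is normal, and $B'\subset A'[1/p]$ is integral over $A'$. So $A'\to\widetilde B$ extends to a map $B'_j\to\widetilde B$ for some $j$. It follows that $B'_j$ has slopes $\nu'$. Since $V'_j$ is finite over $U'$, the map $\widetilde V\to V'_j$ is dominant. We obtain inclusions of function fields
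\[
\F(U')\subset\F(V'_j)\subset\F(\widetilde V).
\]
The outer extension is separable, so $\F(V_j')/\F(U')$ is separable and $b'_j=0$. By Theorem \ref{thm:structure}, $\nu'\in\cN(\lambda',\cZ)$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
For (1), choose one $M$ that works in Proposition \ref{prop:fern} for all of the finitely many pairs $(\nu,w)$. For $C$ large, every resulting sequence $\nu'$ is separated. The sequence $\nu'-\overline t=(\nu_{w(i)})_i$ determines $\nu$ and $w$, because $\nu$ is strictly increasing. So $(\nu,w)\mapsto\nu'$ is injective.

For (2), by (c) a general $\rb\in\cX_\sigma$ is upper triangular, with diagonal characters satisfying $\overline\chi_i/\overline\chi_j\neq1,\overline\epsilon$ for $i\neq j$. Choose crystalline characters $\psi_i$ lifting the fixed restrictions of the $\overline\chi_i$ to inertia. Their weights $\lambda_{\kappa,i}$ can be changed by multiples of $q-1$. We may therefore assume that they are non-negative and that $\lambda_{\kappa,i+1}-\lambda_{\kappa,i}\geq2$.

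Consider the lifts of $\rb$ that preserve a lift of its flag, with inertia acting on the graded pieces through the $\psi_i$; compare \cite[\S2.4.2]{CHT}. The lifted flag is unique because the $\overline\chi_i$ are distinct. So these lifts are represented by a quotient $R^{\mathrm{ord}}$ of the universal lifting ring.

Let $\mathfrak n$ be the space of strictly upper triangular matrices, of dimension $d=n(n-1)/2$. By local duality, $H^0(G_K,\mathfrak n)=H^2(G_K,\mathfrak n)=0$. Hence $R^{\mathrm{ord}}$ is formally smooth. The flag, the unramified twists and the cocycles in $\mathfrak n$ contribute $d$, $n$ and $(g+1)d$ to its relative dimension, which is therefore $n^2+gd$.

By Lemma \ref{lem:cris}, all points of $R^{\mathrm{ord}}$ are crystalline of type $\lambda$, with the separated slopes $\nu_i=\frac1g\sum_\kappa\lambda_{\kappa,i}$. Thus $\cX_\sigma$ is a component of the special fiber of $\cX^\lambda$. By (d), $R^{\mathrm{ord}}$ is an irreducible component of $R^\lambda_\rb$. So $\nu\in\cN(\lambda,\cX_\sigma)$.
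\end{proof}

\section{Examples in dimension two}\label{sec:examples}

In this section $n=2$ and $p>2$. The Breuil--M\'ezard cycle of a Serre weight $\sigma$ is $\cX_\sigma$, unless $\sigma$ is a twist of the Steinberg representation $\mathrm{St}$. In that case it is $\cX_\sigma$ plus the component of the corresponding character \cite[\S8.6]{EG}. So whenever the conjecture holds and $\dim\sigma>1$, the multiplicity of $\cX_\sigma$ equals the multiplicity of $\sigma$ in the reduction of the locally algebraic type.

\subsection{Kisin varieties with one point}

\begin{cor}
Fix $e$, and let $p$ be sufficiently large in terms of $e$. Let $K/\Qp$ be totally ramified of degree $e$, and let $\lambda$ be $(0,2)$ at every embedding. For $0\leq j\leq e/2$, put $\sigma_j=\Sym^{e-2j}\otimes\det^j$. For general $\rb\in\cX_{\sigma_j}$, the Kisin variety of $\rb$ of height at most $2$ has one point. The ring $R^\lambda_\rb$ has exactly
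\[
\binom ej-\binom e{j-1}
\]
irreducible components, all formally smooth.
\end{cor}

\begin{proof}
Bartlett \cite{Ba} proved the crystalline Breuil--M\'ezard conjecture for $\GL_2(K)$ when the weights are small relative to $p$. So $m$ is the multiplicity of $\sigma_j$ in $(\F^2)^{\otimes e}$. This is the displayed number, and it is less than $p$. Now apply Corollary \ref{cor:count}.

Let $\fM$ and $\fM'$ be two points of the Kisin variety, and let $a$ be the least integer with $u^a\fM'\subset\fM$. Applying Frobenius gives $pa\leq a+2e$. So $a\leq0$ once $p-1>2e$, and by symmetry $\fM=\fM'$.
\end{proof}

For $e=2j$ this is the $j$th Catalan number. No invariant of the mod $p$ Kisin module can separate these components.

\subsection{Wild descent data}

\begin{cor}
Let $K$ be arbitrary, and let $\theta$ be a character of $\cO_K^\times$ of $p$-power order and conductor $r\geq2$. For general $\rb\in\cX_{\mathrm{St}}$, the potentially Barsotti--Tate deformation ring of type $\theta\oplus\theta^{-1}$ has at least $r$ irreducible components.
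\end{cor}

\begin{proof}
The Breuil--M\'ezard conjecture holds for these types by Gee and Kisin \cite{GK}; see \cite[\S8.6]{EG}. The type reduces to the permutation representation on $\mathbb P^1(\cO_K/\pi^r)$. This is induced from the permutation representation of the Iwahori subgroup on $\pi\cO_K/\pi^r$.

On that set the finite diagonal torus has one fixed point and $1+q+\dots+q^{r-2}$ other orbits. Each orbit contributes one trivial character. The induction of a character to $\GL_2(\F_q)$ contains $\mathrm{St}$ once if the character is trivial, and not otherwise. Hence
\[
m=1+(1+q+\dots+q^{r-2}).
\]
Its base $p$ digits have sum $r$, and Corollary \ref{cor:count} applies.
\end{proof}

\end{document}
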